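\documentclass{amsart}
\usepackage{amssymb,mathrsfs}
\newcommand{\kk}{\Bbbk}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\g}{\mathfrak g}
\newcommand{\hg}{\widehat{\mathfrak g}}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fo}{\mathfrak o}
\newcommand{\fv}{\mathfrak v}
\newcommand{\W}{\mathscr W}
\newcommand{\Cat}{\mathcal C}
\newcommand{\OO}{\mathcal O}
\newcommand{\vac}{|0\rangle}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Res}{Res}
\theoremstyle{plain}
\newtheorem{Th}{Theorem}[subsection]
\newtheorem{MainTh}{Main Theorem}
\newtheorem{Pro}[Th]{Proposition}
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Co}[Th]{Corollary}
\theoremstyle{remark}
\newtheorem{Rem}[Th]{Remark}
\renewcommand{\theenumi}{\roman{enumi}}

\title[Premet's theorems for affine Lie algebras]
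{Premet's equivalence and the Kac--Weisfeiler theorem for affine Lie algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\g$ be a simple Lie algebra in characteristic $p$ greater than the
Coxeter number, and let $f\in\g$ be nilpotent. We prove that, at every level,
Drinfeld--Sokolov reduction is an equivalence from the smooth modules over the
affine Lie algebra $\hg$ whose $p$-centre is supported on the loop space of the
Slodowy slice at $f$ to the modules over a modular affine $\W$-algebra. If the
level is not in the prime field, it follows that the restricted affine vertex
algebra is Morita equivalent to the restricted $\W$-algebra of every nilpotent
element. We also prove the affine form of the Kac--Weisfeiler conjecture at
levels in the prime field, and at all levels for nilpotent $p$-characters.
\end{abstract}

\maketitle
\tableofcontents

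\section{Introduction}

Let $\kk$ be an algebraically closed field of characteristic $p$, let $G$ be a
simple, simply connected group over $\kk$, and let $\g$ be its Lie algebra. We
assume that $p$ exceeds the Coxeter number $h$. Two theorems of A.~Premet
describe the $\g$-modules with $p$-character $\chi\in\g^*$. Put
$2d=\dim G\cdot\chi$. The first theorem \cite{P1}, conjectured by V.~Kac and
B.~Weisfeiler \cite{VK}, says that $p^d$ divides the dimension of every such
module. The second \cite{P3} says that, for nilpotent $\chi$, these modules form
a category equivalent to that of modules over a reduced finite $\W$-algebra.
L.~Topley \cite{T} and S.~Goodwin and L.~Topley \cite{GT} extended the second
theorem to families of $p$-characters and unreduced finite $\W$-algebras.

Much less is known for the affine Lie algebra $\hg$. O.~Mathieu \cite{M}
determined the character of the simple module of highest weight $-\rho$.
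T.~Arakawa and W.~Wang \cite{AW} introduced the $p$-centre of the affine vertex
algebra $V^k(\g)$, and in \cite[Section 5]{AW} they posed the problem of
developing the representation theory of $\hg$ for nilpotent and semisimple
$p$-characters. Later work concerns restricted quotients \cite{JLM}, the centre
at the critical level \cite{ATV}, and the Harish-Chandra centre at the other
levels \cite{DL}. In this paper we prove affine analogues of both theorems of
Premet.

\smallskip

Write $a(j)=a\otimes t^j$ and $\xi(a(j))=a(j)^p-a^{[p]}(pj)$. A smooth
$\hg$-module has {\em $p$-character} $A\in\g(\!(t)\!)$ if every $\xi(a(j))$ acts
on it as the scalar $(\Res\, t^j(A|a))^p$. Let $f\in\g$ be nilpotent and let
$f+\fv$ be a Slodowy slice (Section \ref{ss:nilp}). Denote by $\Cat_k(f)$ the
category of smooth $\hg$-modules of level $k$ on which
\begin{equation}\label{eq:slice}
 \xi(a(j))=(f|a)^p\,\delta_{j,-1}\qquad(a\in\fv^\perp,\ j\in\Z).
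\end{equation}
It contains all the modules whose $p$-character lies in $f+\fv(\!(t)\!)$. In
Section \ref{s:W} we define a vertex algebra $\W^k(\g,f)$ and a functor $H$ by
quantum Hamiltonian reduction with respect to the loop algebra of Premet's
subalgebra $\m$.

\begin{MainTh}\label{M1}
Let $k\in\kk$ be arbitrary.
\begin{enumerate}
\item {\rm(Theorem \ref{Th:PBW}, Proposition \ref{Pro:cc})} The vertex algebra
$\W^k(\g,f)$ is freely generated by $\dim\g^f$ vectors, whose weights are given
by the same rule as in characteristic zero. For $k\ne-h^\vee$ it is conformal,
with the central charge of \cite{KRW}.
\item {\rm(Theorem \ref{Th:equiv})} The functor $H$ is an equivalence from
$\Cat_k(f)$ to the category of all $\W^k(\g,f)$-modules.
\end{enumerate}
\end{MainTh}

Thus $H$ matches the simple objects on the two sides, and the graded characters
differ by an explicit product (Corollary \ref{Co:ch}).

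The closest results in characteristic zero are due to T.~Arakawa and S.~Raskin.
For principal $f$, Arakawa \cite{A} proved that the ``$-$'' reduction is exact
on the category $\OO$ and takes a simple module to a simple module or to zero.
Raskin \cite{R} identified the derived category of the principal $\W$-algebra
with the Whittaker category of $\hg$. Main Theorem \ref{M1} is a statement about
abelian categories of ordinary smooth modules, and no nonzero object is sent to
zero.

\smallskip

When $k\notin\Fp$, the loop group acts on $p$-characters by gauge
transformations, and it can move the zero $p$-character into any slice. This
gives a phenomenon with no counterpart for $\g$. Let $\W^k_0(\g,f)$ be the
quotient of $\W^k(\g,f)$ by the augmentation ideal of its $p$-centre.

\begin{MainTh}[Theorems \ref{Th:restricted} and \ref{Th:typeA}]\label{M2}
Let $k\notin\Fp$.
\begin{enumerate}
\item For every nilpotent $f$, the category of smooth $\hg$-modules of level $k$
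with $p$-character $0$ is equivalent to the category of $\W^k_0(\g,f)$-modules.
\item Let $\g=\mathfrak{sl}_n$. For every $A\in\g(\!(t)\!)$, the category of
smooth $\hg$-modules of level $k$ with $p$-character $A$ is equivalent to the
category of modules over the principal $\W$-algebra with a fixed character of
its $p$-centre.
\end{enumerate}
\end{MainTh}

Our last result is the analogue of the Kac--Weisfeiler conjecture. The number
$p$ is replaced by the graded dimension of a restricted $\beta\gamma$-system,
\[
 \mathcal F(q)=p\prod_{j\ge1}\left(\frac{1-q^{pj}}{1-q^j}\right)^2 .
\]

\begin{MainTh}[Theorem \ref{Th:KW}]\label{M3}
Let $\chi\in\g^*$ and $2d=\dim G\cdot\chi$. Suppose that $k\in\Fp$ or that
$\chi$ is nilpotent. Let $M=\bigoplus_{m\ge0}M_m$ be a graded $\hg$-module of
level $k$ with $p$-character $\chi t^{-1}$ and $\dim M_m<\infty$. Then
\[
 \sum_{m\ge0}q^m\dim M_m\ \in\ \mathcal F(q)^d\cdot\Z_{\ge0}[[q]].
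\]
\end{MainTh}

Here $\g^*$ is identified with $\g$. The constant term is Premet's theorem for
$M_0$.

We point out two limits of these results. We define $\W^k(\g,f)$ directly over
$\kk$ and without ghosts, as is done for finite $\W$-algebras. For
$\g=\mathfrak{sl}_2$, $f\neq0$ and $k\ne-2$ we identify it with the Virasoro
vertex algebra, but in general we do not compare it with the reduction modulo
$p$ of the BRST construction of \cite{FF,KRW}. Also, Main Theorem \ref{M3} does
not treat non-nilpotent $\chi$ when $k\notin\Fp$.

\smallskip

Here is the plan of the paper. Section \ref{s:one} studies the reduction of an
arbitrary vertex algebra by one field, and shows that it is fully faithful on
modules once a conjugate field exists. Section \ref{s:affine} introduces a
family of induced modules $Q_n$ and computes their associated graded modules.
In Section \ref{s:W} we reduce by the fields of $\m$ one after another, find the
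conjugate fields, and prove the PBW theorem. Section \ref{s:equiv} proves the
equivalence. Sections \ref{s:nonint} and \ref{s:KW} contain the proofs of Main
Theorems \ref{M2} and \ref{M3}.

\medskip
\noindent{\em Notation.}
Vertex algebras over $\kk$ and their modules are defined by the Borcherds
identity, as in \cite{AW,JLM}. Modules carry no grading unless we say so. We
write $u(\fc)$ for the restricted enveloping algebra of $\fc$, and
$[p]_x=1+x+\dots+x^{p-1}$.

\section{Reduction by One Field}\label{s:one}

\subsection{The Setting}\label{ss:setting}
Let $V$ be a vertex algebra over $\kk$, and let $\beta\in V$ satisfy
\begin{equation}\label{eq:beta}
 \beta_{(j)}\beta=0\quad(j\ge0),\qquad \beta_{(-1)}^{\,p}\vac=0 .
\end{equation}
Put $\beta_j=\beta_{(j)}$. On a $V$-module $M$ the operators $\beta_j$ commute.
Also $\beta_j^p=0$, because $0=Y(\beta,z)^p=\sum_j\beta_j^pz^{-p(j+1)}$. For
$c\in\Z$ set
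\[
 M^c=\{v\in M;\ \beta_jv=0\text{ for all }j\ge c\},\qquad
 H_{\beta,c}(M)=M^c\Big/\sum_{j<c}\beta_jM^c .
\]
This is a form of the functor of semi-invariants of A.~Voronov \cite{V}.

The space $C=V^0$ is the commutant of $\beta$. It is a vertex subalgebra of $V$,
the vector $\beta$ is central in it, and $\sum_{j<0}\beta_jC$ is the ideal
generated by $\beta$. Hence $H_\beta(V):=H_{\beta,0}(V)$ is a vertex algebra.
The modes of $C$ commute with every $\beta_j$, so they act on $H_{\beta,c}(M)$,
where $\beta$ acts as zero. Thus $H_{\beta,c}(M)$ is an $H_\beta(V)$-module.

\subsection{Conjugate Fields}
We call $\gamma\in V$ a {\em conjugate} of $\beta$ if
\[
 \beta_j\gamma=\delta_{j,0}\vac\qquad(j\ge0).
\]
No condition is put on the products of $\gamma$ with itself. For the rest of
Section \ref{s:one} we assume that a conjugate exists. Put
$\gamma_j=\gamma_{(-1-j)}$, so that
\[
 Y(\gamma,z)=\sum_j\gamma_jz^j,\qquad [\beta_i,\gamma_j]=\delta_{i,j}.
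\]
A vector of a $V$-module is killed by $\beta_j$ for $j\gg0$ and by $\gamma_j$
for $j\ll0$.

\begin{Lem}\label{Lem:dec}
For every $V$-module $M$ and every $c\in\Z$ we have
\[
 M^{c+1}=\bigoplus_{a=0}^{p-1}\gamma_c^aM^c,\qquad
 M=\bigoplus_\alpha\gamma^\alpha M^c .
\]
Here $\gamma^\alpha=\cdots\gamma_{c+1}^{\alpha_{c+1}}\gamma_c^{\alpha_c}$ runs
over the finite products with $0\le\alpha_j<p$, and each $\gamma^\alpha$ is
injective on $M^c$.
\end{Lem}
\begin{proof}
Both $\beta_c$ and $\gamma_c$ preserve $M^{c+1}$. For $v\in M^c$ we have
$\beta_c\gamma_c^av=a\gamma_c^{a-1}v$, which gives the directness of the first
sum and the injectivity. If $v\in M^{c+1}$ is killed by $\beta_c^{a+1}$ with
$a<p$, then $v-\gamma_c^a\beta_c^av/a!$ is killed by $\beta_c^a$. As
$\beta_c^p=0$, induction on $a$ proves the first formula. Iterating it and using
$M=\bigcup_LM^L$, we get the second.
\end{proof}

\begin{Pro}\label{Pro:exact}
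The operator $\beta_c^{p-1}$ induces a natural isomorphism
$H_{\beta,c+1}(M)\cong H_{\beta,c}(M)$ of $H_\beta(V)$-modules. Denote this
module by $H_\beta(M)$. The functor $H_\beta$ is exact, commutes with direct
sums, and kills no nonzero module. Every element of $H_\beta(M)$ is the class of
a vector in
\[
 M^{[c]}:=\{v\in M^c;\ \gamma_jv=0\text{ for all }j<c\}
\]
for some $c$.
\end{Pro}
\begin{proof}
By Lemma \ref{Lem:dec}, the map $\beta_c^{p-1}:M^{c+1}\to M^c$ is surjective
with kernel $\beta_cM^{c+1}$. Hence, for $c'<c$, the composite $M^c\to M^{c'}$
is surjective with kernel $\sum_{c'\le j<c}\beta_jM^c$. So each $H_{\beta,c}(M)$
is the inductive limit of the spaces $M^{c'}$ as $c'\to-\infty$. The functor
$M\mapsto M^{c'}$ is a direct summand of the identity functor, so it is exact
and commutes with direct sums. The same then holds for $H_\beta$.

Let $v\in M^c$, and choose $c'<c$ such that $\gamma_jv=0$ for $j<c'$. The image
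of $v$ in $M^{c'}$ lies in $M^{[c']}$, which proves the last assertion.

The map $\beta_c^{p-1}$ sends $M^{[c+1]}$ to $M^{[c]}$, and it is injective
there because $\gamma_c^{p-1}\beta_c^{p-1}v=(p-1)!\,v$. Hence $M^{[c]}$ embeds
in $H_\beta(M)$. Now let $0\ne v\in M$, and choose $c$ with $\gamma_jv=0$ for
$j<c$. Apply operators $\beta_j$ with $j\ge c$ to $v$ for as long as the result
is nonzero. This stops after finitely many steps, at a nonzero vector of
$M^{[c]}$. So $H_\beta(M)\neq0$.
\end{proof}

\subsection{Submodules}

\begin{Th}\label{Th:sub}
Every $H_\beta(V)$-submodule of $H_\beta(M)$ equals $H_\beta(M')$ for a
$V$-submodule $M'$ of $M$. The functor $H_\beta$ is fully faithful.
\end{Th}
\begin{proof}
Since $H_\beta$ commutes with sums of submodules, it is enough to treat the
submodule generated by the class of one vector $v\in M^{[c]}$.

Applying $\beta_i$ with $i\ge0$, we see that
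\begin{equation}\label{eq:inC}
 \gamma_{(j)}C\subset C,\quad\gamma_{(j)}\gamma\in C\quad(j\ge0),\qquad
 \gamma_{(-1)}^{\,p}\vac\in C .
\end{equation}
The last inclusion holds because
$[\beta_0,\gamma_0^p]=p\gamma_0^{p-1}=0$. By the commutator formula, the
brackets $[\gamma_i,\gamma_j]$ and $[\gamma_i,a_{(n)}]$ for $a\in C$ are linear
combinations of modes of $C$.

Let $N_0\subset M^c$ be the $C$-submodule generated by $v$. It is stable under
$\gamma_j$ for $j<c$. Let $N_r$ be the span of the spaces
$\gamma_{j_1}\cdots\gamma_{j_s}N_0$ with $s\le r$, and put $M'=\bigcup_rN_r$.
Each $N_r$ is stable under $C$. By Lemma \ref{Lem:dec}, the vertex algebra $V$
is generated by $C$ and $\gamma$, so $M'$ is a $V$-submodule.

On $\bigoplus_rN_r/N_{r-1}$ the $\gamma_j$ induce commuting operators
$\bar\gamma_j$ of degree one, and $\bar\gamma_j=0$ for $j<c$. The field of
$\gamma_{(-1)}^{\,p}\vac$ is an iterated normally ordered product. Its symbol in
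degree $p$ is
\[
 \Big(\sum_j\bar\gamma_jz^j\Big)^p=\sum_j\bar\gamma_j^{\,p}z^{pj}.
\]
But this field preserves each $N_r$, by \eqref{eq:inC}. Hence
$\bar\gamma_j^{\,p}=0$, and $M'=\sum_\alpha\gamma^\alpha N_0$ with
$\gamma^\alpha$ as in Lemma \ref{Lem:dec}. That lemma now gives $(M')^c=N_0$.
So $H_\beta(M')$ is the image of $N_0$, which is the submodule generated by the
class of $v$.

An exact functor that kills no nonzero object is faithful. Let
$\varphi:H_\beta(M_1)\to H_\beta(M_2)$ be a homomorphism. Its graph is
$H_\beta(\Gamma)$ for a submodule $\Gamma\subset M_1\oplus M_2$. The projection
$\Gamma\to M_1$ is an isomorphism, because $H_\beta$ kills its kernel and
cokernel. Thus $\Gamma$ is the graph of a homomorphism inducing $\varphi$.
\end{proof}

\subsection{Conformal Vectors}
Suppose that $V$ is graded by weights in $\frac12\Z$ and that $\beta,\gamma$ are
homogeneous. A vector $L$ of weight $2$, with modes $L_m=L_{(m+1)}$, is
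{\em conformal of central charge $c$} if $L_{-1}$ is the translation operator,
$L_0$ acts by the weight modulo $p$, and $L_mL=\delta_{m,2}\frac c2\vac$ for
$m\ge1$.

\begin{Lem}\label{Lem:conf}
Let $L$ be conformal of central charge $c$. Suppose that $\beta$ has weight
$\Delta$ and that $L_m\beta=0$ for $m\ge1$. Then $H_\beta(V)$ has a conformal
vector of central charge $c-2(6\Delta^2-6\Delta+1)$, whose modes of index
$m\ge-1$ are induced by the $L_m$.
\end{Lem}
\begin{proof}
We have $[L_m,\beta_j]=((m+1)(\Delta-1)-j)\beta_{m+j}$. It follows that
$L-L'\in C$, where
\[
 L'=(\Delta-1)\beta_{-2}\gamma_0\vac+\Delta\,\beta_{-1}\gamma_1\vac .
\]
By \eqref{eq:inC}, the modes $L'_{(j)}$ with $j\ge0$ map $C$ into
$\sum_{i<0}\beta_iC$. So the nonnegative modes of $L-L'$ act on $H_\beta(V)$ as
those of $L$. For $m\ge1$, modulo $\sum_{i<0}\beta_iV$,
\[
 L_mL'\equiv\delta_{m,2}\big((\Delta-1)(3\Delta-1)+\Delta(3\Delta-2)\big)\vac
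 =\delta_{m,2}(6\Delta^2-6\Delta+1)\vac .
\]
Finally, $C\cap\sum_{i<0}\beta_iV=\sum_{i<0}\beta_iC$ by Lemma \ref{Lem:dec}.
Hence the class of $L-L'$ has the stated properties.
\end{proof}

\section{Affine Lie Algebras in Characteristic $p$}\label{s:affine}

\subsection{The $p$-Centre}
Let $(\,|\,)$ be the normalized invariant form of $\g$. It is nondegenerate and
defined over $\Fp$. The Lie algebra $\hg=\g[t,t^{-1}]\oplus\kk K$ has the
bracket
\[
 [a(i),b(j)]=[a,b](i+j)+i\delta_{i+j,0}(a|b)K .
\]
It is restricted, with $a(j)^{[p]}=a^{[p]}(pj)$ and $K^{[p]}=K$. The map
$\xi(u)=u^p-u^{[p]}$ is $p$-semilinear and takes values in the centre of
$U(\hg)$. A module is {\em smooth} if each vector is killed by $a(j)$ for all
$a$ and all $j\gg0$. We use the following facts.

\begin{Th}[\cite{AW,JLM}]\label{Th:AW}
The $V^k(\g)$-modules are the smooth $\hg$-modules of level $k$. For $a\in\g$,
the vector $\xi(a(-1))\vac$ is central in $V^k(\g)$, and its field is
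$\sum_j\xi(a(j))z^{-p(j+1)}$.
\end{Th}

\subsection{Nilpotent Elements}\label{ss:nilp}
Let $f\in\g$ be nilpotent and put $\chi=(f|\,\cdot\,)$. A cocharacter
associated with $f$ gives, after inversion, a grading $\g=\bigoplus_i\g_i$ with
$f\in\g_{-2}$ and $\g^f\subset\bigoplus_{i\le0}\g_i$ \cite[Section 5]{J2}. Let
$h_0\in\g_0$ be the element which acts on $\g_i$ by $i$. The form
$\chi([\,\cdot\,,\cdot\,])$ has radical $\g^f$ and pairs $\g_i$ with $\g_{2-i}$.
Choose a Lagrangian subspace $\mathfrak l\subset\g_1$, and set
\[
 \m=\mathfrak l\oplus\bigoplus_{i\ge2}\g_i .
\]
Then $\chi([\m,\m])=0$. Since $p>h$, every nilpotent element $x$ satisfies
$x^{[p]}=0$. This applies to all $x\in\m$ and to all $x\in\g_i$ with $i\ne0$.

Choose a graded complement $\fo\supset\m$ of $\g^f$ in $\g$, and put
$\fv=\fo^\perp$. Then $\fv$ is a graded complement of $[\g,f]$, and $\m$ is
Lagrangian in $\fo$. In particular $d:=\dim\m=\frac12\dim G\cdot f$. Fix bases
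$x_1,\dots,x_d$ of $\m$ and $z_1,\dots,z_r$ of $\g^f$, and elements
$y_1,\dots,y_d\in\fo$, such that
\begin{gather*}
 x_i\in\g_{a_i},\quad y_i\in\g_{2-a_i},\quad z_s\in\g_{2-b_s},\\
 a_1\ge\dots\ge a_d\ge1,\qquad b_s\ge2,\qquad \chi([x_i,y_j])=\delta_{i,j}.
\end{gather*}
Together they form a basis of $\g$. By the ordering of the degrees,
\begin{equation}\label{eq:central}
 [\m,x_i]\subset\ker\chi\cap\sum_{i'<i}\kk x_{i'} .
\end{equation}

Let $\bar U$ be the quotient of $U(\hg)$ by the relations $K=k$ and
\eqref{eq:slice}. Let $V_0$ be the quotient of $V^k(\g)$ by the ideal generated
by the vectors $(\xi(a(-1))-\chi(a)^p)\vac$ for $a\in\fo$. By Theorem
\ref{Th:AW}, $\Cat_k(f)$ is the category of $V_0$-modules. Put
\[
 \beta_i(j)=x_i(j)-\chi(x_i)\delta_{j,-1}.
\]
We call $\beta_i(j)$, $y_i(j)$ and $z_s(j)$ the {\em generators} of $\bar U$.
They satisfy $\beta_i(j)^p=0$ and $y_i(j)^p=y_i^{[p]}(pj)$. A monomial in the
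generators is {\em reduced} if the exponents of all $\beta_i(j)$ and $y_i(j)$
are less than $p$. By the PBW theorem, the reduced ordered monomials form a
basis of $\bar U$, for any ordering of the generators.

\subsection{The Modules $Q_n$}
The following subalgebras are versions of the ones used by Raskin \cite{R} for
principal $f$. For $n\ge0$ put
\[
 \mathfrak i_n=\sum_it^{n(2-i)}\g_i[t]+\sum_it^{-ni}(\m\cap\g_i)[t],\qquad
 \psi(a(j))=\chi(a)\delta_{j,-1}.
\]
Comparing exponents of $t$, one sees that $\mathfrak i_n$ is a restricted
subalgebra of $\hg$, and that $\psi$ vanishes on its brackets and its $p$-th
powers. The space $\{u-\psi(u);\ u\in\mathfrak i_n\}$ is spanned by the
generators
\begin{equation}\label{eq:ann}
 \beta_i(j)\ \ (j\ge-na_i),\qquad y_i(j)\ \ (j\ge na_i),\qquad
 z_s(j)\ \ (j\ge nb_s).
\end{equation}
We call these the {\em annihilators}, and the other generators the
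{\em creators}. Let $Q_n\in\Cat_k(f)$ be the quotient of $\bar U$ by the left
ideal generated by the annihilators, and let $v_n$ be the image of $1$. The
reduced ordered monomials in the creators, applied to $v_n$, form a basis of
$Q_n$. Note that $Q_0=V_0$.

For $a\in\g_i$, give $a(j)$ the {\em weight} $-j-i/2$ and the {\em Kazhdan
degree} $2-i$. The weight defines a grading
$Q_n=\bigoplus_\Delta(Q_n)_\Delta$. Let $F_mQ_n$ be the span of the vectors
$u_1\cdots u_lv_n$, where the $u_i$ are generators whose degrees add up to at
most $m$. Replacing a product by a commutator, or a $p$-th power by its value,
lowers the degree. Hence $F_mQ_n$ is spanned by the basis monomials of degree at
most $m$, and
\[
 B:=\gr^FQ_n=\kk[\,\bar u;\ u\text{ a creator}\,]\big/
 \big(\bar\beta_i(j)^p,\ \bar y_i(j)^p\big).
\]
A creator $u$ acts on $B$ as multiplication by $\bar u$. An annihilator $u$ maps
$F_m$ to $F_{m+\deg u-2}$. It induces the derivation of $B$ which sends
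$\bar u'$ to the symbol of $[u,u']v_n$ in degree $\deg u+\deg u'-2$.

Fix a real number $\epsilon>0$ with $\epsilon a_i<1$ and $\epsilon b_s<1$ for
all $i,s$.

\begin{Lem}\label{Lem:fin}
The space $F_m(Q_n)_\Delta$ is finite-dimensional, and it is zero for $m\ll0$.
If $n\ge1$, it is zero whenever $\Delta+(n+\epsilon-\frac12)m<0$. If $n=0$, the
weights are bounded below and the weight spaces are finite-dimensional.
\end{Lem}
\begin{proof}
Let $n\ge1$, and put
$\delta=\text{weight}+(n+\epsilon-\frac12)\cdot\text{degree}$. For $a\in\g_i$ we
have $\delta(a(j))=(n+\epsilon)(2-i)-j-1$. By \eqref{eq:ann}, $\delta$ is
positive on the creators, and only finitely many creators lie below any given
bound. This proves the claims for $n\ge1$.

Let $n=0$. Only finitely many creators have weight below a given bound. Those of
weight $\le0$ are among the $\beta_i(j)$, whose exponents are less than $p$.
\end{proof}

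\subsection{The Structure of $\gr^FQ_n$}
Let $\fa$ be the span of the annihilators $\beta_i(j)$. It is a Lie algebra with
zero $p$-map. Let $D_{i,j}$ be the derivation of $B$ induced by
$\beta_i(j)\in\fa$. These derivations define an action of $u(\fa)$ on $B$.

Bigrade $u(\fa)$ by giving $\beta_i(j)$ the degree $-a_i$ and the weight
$-j-a_i/2$ of the operator $D_{i,j}$. The homogeneous components are
finite-dimensional. The graded dual of the Hopf algebra $u(\fa)$ is
\[
 \OO=\kk[\theta_{i,j};\ j\ge-na_i]/(\theta_{i,j}^p),
\]
where the $\theta_{i,j}$ are dual to the elements $\beta_i(j)$ of a PBW basis.
The Lie algebra $\fa$ acts on $\OO$ by $(x\varphi)(u)=\varphi(ux)$. Let $\bar B$
be the quotient of $B$ by all the $\bar y_i(j)$, and define
\[
 \Theta:B\to\OO\otimes\bar B,\qquad
 \Theta(b)(u)=\text{the image of $u\cdot b$ in $\bar B$}.
\]
This makes sense because almost all PBW monomials kill $b$. Indeed, $D_{i,j}$
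lowers $\delta$ by $j+(n+\epsilon)a_i$ if $n\ge1$, and it lowers the weight by
$j+a_i/2$ if $n=0$.

The next statement is an infinitesimal arc version of the slice isomorphism of
W.~L.~Gan and V.~Ginzburg \cite{GG}.

\begin{Pro}\label{Pro:Theta}
The map $\Theta$ is an $\fa$-equivariant isomorphism of bigraded algebras.
\end{Pro}
\begin{proof}
It is an equivariant homomorphism, since $\fa$ acts by derivations. The constant
term of $D_{i,j}\bar u$, for a creator $u$ coming from $a(l)$, is
$\chi([x_i,a])\delta_{j+l,-1}$. So, modulo the square of the augmentation ideal,
\[
 \Theta(\bar y_i(-1-j))\equiv\theta_{i,j},\qquad
 \Theta(\bar z_s(j))\equiv\bar z_s(j),\qquad
 \Theta(\bar\beta_i(j))\equiv\bar\beta_i(j).
\]
Now $y_i(-1-j)$ is a creator exactly when $j\ge-na_i$, and it has the same
bidegree as $\theta_{i,j}$. Thus the two algebras have the same bigraded
dimensions, which are finite by Lemma \ref{Lem:fin}. In particular each
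homogeneous component of $\OO\otimes\bar B$ meets a high power of the
augmentation ideal trivially. So $\Theta$ is surjective, and hence bijective.
\end{proof}

\section{Modular Affine $\W$-Algebras}\label{s:W}

\subsection{A Lemma on Filtered Spaces}

\begin{Lem}\label{Lem:free}
Let $N=\bigoplus_\Delta N_\Delta$ be a graded space. Suppose that each
$N_\Delta$ has an exhaustive increasing filtration which is bounded below. Let
$u_1,\dots,u_l$ be commuting homogeneous operators, each shifting the filtration
by a fixed amount, with $u_i^p=0$. Suppose that $\gr N$ is free over
$E=\kk[u_1,\dots,u_l]/(u_i^p)$. Then $N$ is free over $E$, and
\[
 \gr\bigcap_i\ker(u_i|N)=\bigcap_i\ker(u_i|\gr N),\qquad
 \gr\sum_iu_iN=\sum_iu_i\gr N .
\]
\end{Lem}
\begin{proof}
Lift a bihomogeneous $E$-basis of $\gr N$ to homogeneous vectors of $N$. The
monomials of $E$, applied to these lifts, give a basis of $N$ compatible with
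the filtration. Both subspaces in the statement are spanned by parts of this
basis.
\end{proof}

\subsection{Definition of the $\W$-Algebra}
Put $\beta^{(i)}=\beta_i(-1)\vac\in V_0$. Its modes are the $\beta_i(j)$. Define
vertex algebras inductively by
\[
 V_i=H_{\beta^{(i)}}(V_{i-1})\qquad(1\le i\le d).
\]
To see that this makes sense, suppose that all the $\beta^{(i')}$ have classes
in $V_{i-1}$, and that those with $i'<i$ vanish there. By \eqref{eq:central},
$\beta^{(i)}$ then commutes with all of them in $V_{i-1}$. So it satisfies
\eqref{eq:beta}, all the $\beta^{(i')}$ have classes in $V_i$, and those with
$i'\le i$ vanish there. We set
\[
 \W=\W^k(\g,f):=V_d .
\]
The choices made in Section \ref{ss:nilp} are suppressed from the notation.

In the same way, put $Q_n^{(0)}=Q_n$ and
\[
 Q_n^{(i)}=H_{\beta^{(i)},-na_i}(Q_n^{(i-1)}).
\]
This is a $V_i$-module, and $Q_0^{(i)}=V_i$. It is a subquotient $Z_i/N_i$ of
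$Q_n$, and we give it the induced grading and filtration. Let $\OO_i\subset\OO$
be generated by the $\theta_{i',j}$ with $i'>i$. Let $\bar B_i$ be the quotient
of $\bar B$ by the $\bar\beta_{i'}(j)$ with $i'\le i$.

\begin{Pro}\label{Pro:stage}
For $0\le i\le d$, the composite
$B\xrightarrow{\Theta}\OO\otimes\bar B\to\OO\otimes\bar B_i$ induces an
isomorphism
\[
 \gr Q_n^{(i)}=\gr Z_i/\gr N_i\ \cong\ \OO_i\otimes\bar B_i .
\]
In particular $\gr Q_n^{(d)}\cong\kk[\bar z_s(j);\ j<nb_s]$, by the map which
sets all the $\bar y_i(j)$ and $\bar\beta_i(j)$ equal to zero.
\end{Pro}
\begin{proof}
The case $i=0$ is Proposition \ref{Pro:Theta}. Assume the assertion for $i-1$.
The algebra $\OO_{i-1}$ is the graded dual of $u(\fa/\fa')$, where the ideal
$\fa'$ is spanned by the annihilators $\beta_{i'}(j)$ with $i'<i$. By
\eqref{eq:central}, the annihilators $\beta_i(j)$ are central in $\fa/\fa'$.
Hence $D_{i,j}$ acts on $\OO_{i-1}\otimes\bar B_{i-1}$ as
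$\partial/\partial\theta_{i,j}$.

So Lemma \ref{Lem:free} applies to $Q_n^{(i-1)}$ and any finite set of these
annihilators. By Lemma \ref{Lem:fin}, only finitely many of them act
nontrivially on a given space $F_m(Q_n^{(i-1)})_\Delta$. It follows that their
joint kernel $N$ satisfies $\gr N=\OO_i\otimes\bar B_{i-1}$.

A creator $\beta_i(j)$ acts on $\gr N$ as multiplication by the image of
$\Theta(\bar\beta_i(j))$ in $\OO\otimes\bar B_{i-1}$. By \eqref{eq:central},
this image is $1\otimes\bar\beta_i(j)$. Apply Lemma \ref{Lem:free} to $N$ and
finite sets of these creators, and take the union. This gives the assertion for
$i$.
\end{proof}

\begin{Co}\label{Co:gamma}
For each $i$, the vector $\beta^{(i)}\in V_{i-1}$ has a conjugate of weight
$a_i/2$.
\end{Co}
\begin{proof}
Choose $L\ge1$ such that $\beta_i(j)$ kills $(V_{i-1})_{a_i/2}$ for $j\ge L$. By
the preceding proof with $n=0$, the space $V_{i-1}$ is free over the truncated
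polynomial algebra in $\beta_i(0),\dots,\beta_i(L-1)$. These operators kill
$\vac$. Hence $\vac=\prod_{0\le j<L}\beta_i(j)^{p-1}v$ for a homogeneous $v$.
The vector $\beta_i(0)^{p-2}\prod_{0<j<L}\beta_i(j)^{p-1}v$ is the required
conjugate.
\end{proof}

All the results of Section \ref{s:one} therefore apply at every stage. We define
the {\em reduction functor}
\[
 H=H_{\beta^{(d)}}\circ\dots\circ H_{\beta^{(1)}}:\ \Cat_k(f)\to\W\text{-Mod}.
\]
By Proposition \ref{Pro:exact} we have $H(Q_n)=Q_n^{(d)}$.

\subsection{The PBW Theorem}
By Proposition \ref{Pro:stage} with $n=0$, there are vectors
$\tilde w_s\in Z_d\cap F_{b_s}V_0$ of weight $b_s/2$ whose symbols are congruent
to $\bar z_s(-1)$ modulo the $\bar y_i(j)$ and $\bar\beta_i(j)$. Let $w_s\in\W$
be the class of $\tilde w_s$, and write $w_s(j)=(w_s)_{(j)}$. Let
$[v_n]\in H(Q_n)$ be the class of $v_n$.

\begin{Th}\label{Th:PBW}
Let $n\ge0$.
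\begin{enumerate}
\item The ordered monomials in the $w_s(j)$ with $j<nb_s$, applied to $[v_n]$,
form a basis of $H(Q_n)$. This basis is compatible with the filtration, if
$w_s(j)$ is given the degree $b_s$.
\item We have $w_s(j)[v_n]=0$ for $j\ge nb_s$.
\end{enumerate}
In particular, $\W$ is freely generated by $w_1,\dots,w_r$, and
$w_s(j)w_{s'}\in F_{b_s+b_{s'}-1}\W$ for $j\ge0$.
\end{Th}
\begin{proof}
The field of a monomial in $V_0$ is a normally ordered product of divided
derivatives of the generating fields. Hence $(\tilde w_s)_{(j)}$ maps $F_mQ_n$
to $F_{m+b_s}Q_n$. On $B$ it acts as multiplication by the coefficient of
$z^{-j-1}$ in the series obtained by substituting the symbols of these fields
into the symbol of $\tilde w_s$. Modulo the $\bar y_i(l)$ and $\bar\beta_i(l)$,
this coefficient is $\bar z_s(j)$ if $j<nb_s$, and zero otherwise. Together with
Proposition \ref{Pro:stage}, this proves (i) and the last sentence.

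Part (ii) is clear for $n=0$. Let $n\ge1$. The vector $(\tilde w_s)_{(j)}v_n$
lies in $F_{b_s}$ and has weight $b_s/2-j-1$. For $j\ge nb_s$ we have
$(n+\epsilon)b_s-j-1<0$, so it vanishes by Lemma \ref{Lem:fin}.
\end{proof}

\subsection{The Central Charge}

\begin{Pro}\label{Pro:cc}
If $k\ne-h^\vee$, then $\W$ has a conformal vector of central charge
\[
 \frac{k\dim\g}{k+h^\vee}-3k(h_0|h_0)-\sum_{i=1}^d(3a_i^2-6a_i+2).
\]
\end{Pro}
\begin{proof}
Add $\frac12h_0(-2)\vac$ to the Sugawara vector of $V_0$. The result $L$ is
conformal for our weight grading, and its central charge is given by the first
two terms. The vector $\beta^{(i)}$ has weight $1-a_i/2$, and it is killed by
$L_m$ for $m\ge1$ because $(h_0|x_i)=0$. Now apply Lemma \ref{Lem:conf} $d$
times.
\end{proof}

This is the formula of V.~Kac, S.-S.~Roan and M.~Wakimoto \cite{KRW}. For
$\g=\mathfrak{sl}_2$, $f\ne0$ and $k\ne-2$, the weight $2$ space of $\W$ is
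spanned by the free generator. So $\W$ is the universal Virasoro vertex algebra
of central charge $13-6(k+2)-6(k+2)^{-1}$.

\section{The Equivalence}\label{s:equiv}

\subsection{A Universal Property}

\begin{Lem}\label{Lem:univ}
Let $N$ be a $\W$-module and $v\in N$. For $n\gg0$ there is a homomorphism
$H(Q_n)\to N$ which sends $[v_n]$ to $v$.
\end{Lem}
\begin{proof}
Take $n$ so large that $w_s(j)v=0$ for all $s$ and all $j\ge nb_s$. Let
$N'\subset H(Q_n)\oplus N$ be the submodule generated by $v'=([v_n],v)$. By
Theorem \ref{Th:PBW}, the same modes kill $v'$.

Let $F_mN'$ be the span of the vectors $w_{s_1}(j_1)\cdots w_{s_l}(j_l)v'$ with
$\sum b_{s_i}\le m$. By Theorem \ref{Th:PBW} (i) for $n=0$, the modes of
$F_l\W$ map $F_mN'$ to $F_{m+l}N'$. By the last sentence of that theorem and the
commutator formula, the $w_s(j)$ commute on $\gr N'$. So $N'$ is spanned by the
ordered monomials in the $w_s(j)$ with $j<nb_s$, applied to $v'$. Their images
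form a basis of $H(Q_n)$. Hence the first projection $N'\to H(Q_n)$ is
bijective, and $N'$ is the graph of the required homomorphism.
\end{proof}

\subsection{Proof of Main Theorem \ref{M1}}

\begin{Th}\label{Th:equiv}
The functor $H:\Cat_k(f)\to\W\text{\rm-Mod}$ is an equivalence of categories.
\end{Th}
\begin{proof}
Apply Proposition \ref{Pro:exact} and Theorem \ref{Th:sub} at each of the $d$
stages. We find that $H$ is exact, fully faithful and commutes with direct sums,
and that every submodule of $H(M)$ has the form $H(M')$. Let $N$ be a
$\W$-module. By Lemma \ref{Lem:univ} there is a surjection $H(P)\to N$, where
$P$ is a direct sum of modules $Q_n$. Its kernel is $H(P')$ for a submodule
$P'\subset P$. Therefore $N\cong H(P/P')$.
\end{proof}

\subsection{Characters}

\begin{Co}\label{Co:ch}
The functor $H$ gives a bijection between the isomorphism classes of simple
objects of $\Cat_k(f)$ and those of simple $\W$-modules. Suppose that
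$M\in\Cat_k(f)$ is graded by weight, that its weights are bounded below, and
that its weight spaces are finite-dimensional. Grade $H(M)$ by using $c=0$ at
each stage. Then
\[
 \ch M=\ch H(M)\cdot\prod_{i=1}^d\prod_{j\ge0}
 [p]_{q^{\,j+a_i/2}}\,[p]_{q^{\,j+1-a_i/2}} .
\]
\end{Co}
\begin{proof}
Only the formula needs proof, and we may consider the $i$-th stage alone. By
Lemma \ref{Lem:dec}, $\ch M=\ch M^0\prod_{j\ge0}[p]_{q^{j+a_i/2}}$. By the same
lemma, $M^0$ is free over the truncated polynomial algebra in
$\beta_i(-1),\dots,\beta_i(-L)$ for every $L$. Letting $L\to\infty$ gives the
other factor.
\end{proof}

\subsection{The $p$-Centre of $\W$}
The central vectors $\xi(z_s(-1))\vac\in V_0$ have central classes
$\zeta_s\in\W$. We call the vertex subalgebra that they generate the
{\em $p$-centre} of $\W$. The modes of $\zeta_s$ on $H(M)$ are zero or are
induced by the endomorphisms $\xi(z_s(j))$ of $M$. Since $H$ is faithful,
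Theorem \ref{Th:equiv} gives the following.

\begin{Co}\label{Co:fixed}
Let $A\in f+\fv(\!(t)\!)$. Then $H$ is an equivalence from the smooth
$\hg$-modules of level $k$ with $p$-character $A$ to the $\W$-modules on which
\[
 Y(\zeta_s,z)=\sum_j\big(\Res\,t^j(A|z_s)\big)^pz^{-p(j+1)}\qquad(1\le s\le r).
\]
\end{Co}

For $A=f$ the right-hand side is zero, and we obtain the modules over
\[
 \W^k_0(\g,f):=\W/(\zeta_1,\dots,\zeta_r).
\]

\section{Levels Outside the Prime Field}\label{s:nonint}

\subsection{Automorphisms of $\hg$}
Fix a Chevalley basis of $\g$, with root vectors $e_\alpha$. Let $R$ be a
commutative $\kk$-algebra. For $c\in R$ and $m\in\Z$ we have the {\em root
automorphism} $\exp(c\ad e_\alpha(m))$ of $\hg\otimes R$, defined through the
integral form of $\hg$. The next fact reflects that $\hg$ is the Lie algebra of
a Kac--Moody group (cf.\ \cite{DL}).

\begin{Lem}\label{Lem:root}
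Root automorphisms commute with the $p$-map.
\end{Lem}
\begin{proof}
We may take $R=\kk[c]$. Let $\phi$ be the automorphism, and let $\nu$ be the
affine root of $e_\alpha(m)$. The defect $\phi(u^{[p]})-\phi(u)^{[p]}$ is
$p$-semilinear in $u$. It is central, so it has affine weight zero. If $u$ has
affine weight $\mu$, the weights occurring in the defect lie in
$p\mu+\Z_{\ge0}\nu$. So the defect vanishes unless $\mu=0$ or $\mu=-\nu$.

In these two cases $u$ is the sum of an element of the copy of
$\mathfrak{sl}_2$ attached to $\nu$ and an element of weight zero killed by
$\nu$. Both subalgebras are restricted, because $K^{[p]}=K$. On the first,
$\phi$ is conjugation by an element of $SL_2$. On the second it is the identity.
\end{proof}

Let $\n$ be the nilradical of a Borel subalgebra. After conjugation by $G$, we
may assume that it is spanned by root vectors $e_\alpha$. Let $\mathbb E$ be an
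algebraically closed extension of $\kk$, and let $\Lambda$ be its ring of Witt
vectors.

\begin{Lem}\label{Lem:exp}
Let $x\in\n_{\mathbb E}[t,t^{-1}]$, and let $\tilde x\in\n_\Lambda[t,t^{-1}]$ be
a lift. Then $\exp(s\ad\tilde x)$ preserves $\hg_\Lambda[s]$, and its reduction
$\phi_{x,s}$ modulo $p$ commutes with the $p$-map of $\hg_{\mathbb E}[s]$.
\end{Lem}
\begin{proof}
The Lie algebra $\n_\Lambda[t,t^{-1}]$ is nilpotent of class $h-1<p$. So the
denominators in its Campbell--Hausdorff formula are units of $\Lambda$. By
induction on the height of roots, $\exp(s\ad\tilde x)$ is a finite product of
automorphisms $\exp(c\ad e_\alpha(m))$ with $c\in\Lambda[s]$. Now use Lemma
\ref{Lem:root}.
\end{proof}

\subsection{Proof of Main Theorem \ref{M2}}
Define $\lambda\in\kk$ by $\lambda^p=k^p-k$. It is nonzero exactly when
$k\notin\Fp$. For $A\in\g(\!(t)\!)$ define $\eta_A\in\hg^*$ by
\[
 \eta_A(a(j))=\Res\,t^j(A|a),\qquad\eta_A(K)=\lambda .
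\]
A module of level $k$ has $p$-character $A$ if and only if $\xi(u)$ acts on it
as $\eta_A(u)^p$ for all $u\in\hg$. Let $\phi$ be a continuous automorphism
which fixes $K$ and commutes with the $p$-map. Twisting by $\phi$ is an
equivalence of the category of smooth modules of level $k$, and it replaces
$\eta_A$ by $\eta_A\circ\phi$.

\begin{Th}\label{Th:restricted}
Let $k\notin\Fp$ and let $f$ be nilpotent. The category of smooth $\hg$-modules
of level $k$ with $p$-character $0$ is equivalent to the category of
$\W^k_0(\g,f)$-modules.
\end{Th}
\begin{proof}
Choose $\n$ containing $f$. Let $\phi$ be the automorphism of Lemma
\ref{Lem:exp} for $\tilde x=\tilde f(1)$, evaluated at $s=\lambda^{-1}$. Since
$(\tilde f|[\tilde f,\,\cdot\,])=0$, the coefficient of $K$ in $\phi(a(j))$ is
$\lambda^{-1}(f|a)\delta_{j,-1}$. Hence $\eta_0\circ\phi=\eta_f$. Now apply
Corollary \ref{Co:fixed} with $A=f$.
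\end{proof}

In characteristic zero every connection on the punctured disc has an oper
structure \cite{FZ}. In type $A$ this is the cyclic vector lemma, which remains
true in our setting.

\begin{Th}[N.~Katz \cite{K}]\label{Th:Katz}
If $n\le p$, then every differential module of dimension $n$ over
$(\kk(\!(t)\!),d/dt)$ has a cyclic vector.
\end{Th}

\begin{Th}\label{Th:typeA}
Let $\g=\mathfrak{sl}_n$, let $f$ be principal, and let $k\notin\Fp$. For every
$A\in\g(\!(t)\!)$ there is $A'\in f+\fv(\!(t)\!)$ such that the smooth modules
of level $k$ with $p$-character $A$ form a category equivalent to the category
of $\W$-modules attached to $A'$ in Corollary \ref{Co:fixed}.
\end{Th}
\begin{proof}
The group $PGL_n(\kk(\!(t)\!))$ acts on the completion of $\hg$ by
\[
 u\mapsto gug^{-1}+\Res\operatorname{tr}(g^{-1}g'u)K .
\]
The units of $\kk[[t]]$ are $n$-th powers, so this group is generated by the
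elementary matrices and $\operatorname{diag}(t,1,\dots,1)$. The elementary
matrices commute with the $p$-map, by Lemma \ref{Lem:root} and continuity. So
does the diagonal matrix, since it permutes the real root vectors, fixes the
imaginary ones, and shifts the coroots by integer multiples of $K$.

Twisting by $g$ replaces $A$ by the traceless part of
$g^{-1}Ag+\lambda g^{-1}g'$. This is the gauge action on the connection
$\lambda\,d/dt+A$. We may take $f=\sum_iE_{i+1,i}$. Since $\lambda\ne0$, Theorem
\ref{Th:Katz} brings the connection to companion form, so we may assume that
$A\in f+\bigoplus_{i\ge0}\g_i(\!(t)\!)$. For $i\ge0$ we have
$\g_i=[f,\g_{i+2}]\oplus(\fv\cap\g_i)$. Thus gauge transformations by elements
of $1+\g_{i+2}(\!(t)\!)$, for $i=0,2,4,\dots$ in turn, move $A$ into
$f+\fv(\!(t)\!)$.
\end{proof}

\section{The Kac--Weisfeiler Theorem for $\hg$}\label{s:KW}

In this section $\chi\in\g^*$ is arbitrary and $2d=\dim G\cdot\chi$. We assume
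that $k\in\Fp$ or that $\chi$ is nilpotent. Let $M=\bigoplus_{m\ge0}M_m$ be a
$\hg$-module of level $k$ such that
\[
 a(j)M_m\subset M_{m-j},\qquad\dim M_m<\infty,\qquad
 \xi(a(j))=\chi(a)^p\delta_{j,0}\ \text{ on }M .
\]

\subsection{Premet's Subalgebra}
Write $\chi=(\sigma+f|\,\cdot\,)$, with $\sigma$ semisimple, $f$ nilpotent and
$[\sigma,f]=0$. The centralizer $\g^\sigma$ is a Levi factor of a parabolic
subalgebra with nilradical $\mathfrak u$. Let $\m_\chi$ be the sum of
$\mathfrak u$ and the subalgebra $\m$ attached to $f\in\g^\sigma$ as in Section
\ref{ss:nilp} (cf.\ \cite{P3,J1}). Then $\m_\chi$ lies in the nilradical $\n$ of
a Borel subalgebra, and
\begin{equation}\label{eq:mchi}
 \dim\m_\chi=d,\qquad\chi([\m_\chi,\m_\chi])=0,\qquad\m_\chi\cap\g^\chi=0 .
\end{equation}
The subalgebra $\m_\chi[t,t^{-1}]\subset\hg$ has zero $p$-map. For
$x=\sum_jx_j(j)$ in it, let $\rho(x)$ be the operator $x-\chi(x_0)$ on $M$. Then
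$\rho$ is a restricted representation.

\subsection{Freeness}
The next lemma plays the role of Premet's theorem on support varieties
\cite{P2}. We keep the field $\mathbb E$ and the ring $\Lambda$ of Lemma
\ref{Lem:exp}.

\begin{Lem}\label{Lem:trace}
For $x\in\n_{\mathbb E}[t,t^{-1}]$ and $y\in\hg_{\mathbb E}$, the element
$\xi([x,y])$ lies in $(\ad x)^{p-1}U(\hg_{\mathbb E})$.
\end{Lem}
\begin{proof}
Choose lifts $\tilde x\in\n_\Lambda[t,t^{-1}]$ of $x$ and
$\tilde\xi\in U(\hg_\Lambda)$ of $\xi(y)$. Since $\xi(y)$ is central, we have
$[\tilde x,\tilde\xi]=p\tilde u$ for some $\tilde u\in U(\hg_\Lambda)$. The
coefficient of $s^p$ in $\exp(s\ad\tilde x)\tilde\xi$ is therefore
\[
 \frac{(\ad\tilde x)^p\tilde\xi}{p!}=\frac{(\ad\tilde x)^{p-1}\tilde u}{(p-1)!}.
\]
On the other hand, Lemma \ref{Lem:exp} and the semilinearity of $\xi$ give
\[
 \phi_{x,s}(\xi(y))=\xi(y+s[x,y]+\cdots)=\xi(y)+s^p\xi([x,y])+O(s^{2p}).
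\]
Compare the coefficients of $s^p$ modulo $p$.
\end{proof}

\begin{Th}[C.~Bendel \cite{B}]\label{Th:Bendel}
Let $\fc$ be a finite-dimensional $p$-nilpotent restricted Lie algebra, and let
$N$ be a $u(\fc)$-module of any dimension. Suppose that $N\otimes\mathbb E$ is
free over $\mathbb E[x]/(x^p)$, for every algebraically closed extension
$\mathbb E$ of $\kk$ and every nonzero $x\in\fc_{\mathbb E}$ with $x^{[p]}=0$.
Then $N$ is free over $u(\fc)$.
\end{Th}

\begin{Pro}\label{Pro:freeM}
Let $\fc$ be a finite-dimensional subalgebra of $\m_\chi[t,t^{-1}]$. Then $M$ is
a free $u(\fc)$-module through $\rho$.
\end{Pro}
\begin{proof}
Let $0\ne x=\sum_jx_j(j)\in\fc_{\mathbb E}$, and fix $j$ with $x_j\ne0$. For
$b\in\g_{\mathbb E}$, the element $\xi([x,b(-j)])$ acts on $M\otimes\mathbb E$
as the scalar
\[
 \chi([x_j,b])^p+j\,(x_j|b)^p(k^p-k).
\]
We claim that this is nonzero for some $b$. If $k\in\Fp$, the claim follows from
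\eqref{eq:mchi}. If $\chi$ is nilpotent, let $i\ge1$ be the lowest degree
occurring in $x_j$, and choose $b$ of degree $2-i$ with $\chi([x_j,b])\ne0$.
Then $(x_j|b)=0$, and the claim follows again.

Put $X=\rho(x)$, so that $X^p=0$. By Lemma \ref{Lem:trace} there is an operator
$u$ on $M\otimes\mathbb E$ with
\[
 1=(\ad X)^{p-1}u=\sum_{a=0}^{p-1}X^auX^{p-1-a}.
\]
Hence $\ker X=X^{p-1}(M\otimes\mathbb E)$, which means that $M\otimes\mathbb E$
is free over $\mathbb E[X]/(X^p)$. Theorem \ref{Th:Bendel} completes the proof.
\end{proof}

\subsection{Proof of Main Theorem \ref{M3}}

\begin{Th}\label{Th:KW}
The series $\mathcal F(q)^{-d}\sum_mq^m\dim M_m$ has nonnegative integer
coefficients.
\end{Th}
\begin{proof}
Fix $L\ge0$. Let $\fc=\bigoplus_j\fc_j$ be the subalgebra generated by the
spaces $\m_\chi t^j$ with $|j|\le L$. It is finite-dimensional because $\m_\chi$
is nilpotent, and $\dim\fc_j=d$ for $|j|\le L$. Let $E$ be a graded complement
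of $\rho(\fc)M$ in $M$. The algebra $u(\fc)$ is local and finite-dimensional, so
Proposition \ref{Pro:freeM} gives a graded isomorphism $u(\fc)\otimes E\cong M$.
Hence, for some integer $e$,
\[
 \ch M=q^e\ch E\cdot\prod_j[p]_{q^{|j|}}^{\dim\fc_j}
 =q^e\ch E\cdot\mathcal F(q)^d\,\big(1+O(q^{L+1})\big).
\]
So $q^e\ch E$ is a power series with nonnegative integer coefficients, and it
agrees with $\mathcal F(q)^{-d}\ch M$ modulo $q^{L+1}$. As $L$ is arbitrary, the
theorem follows.
\end{proof}

\end{document}
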